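\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

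\begin{document}

\title{On the law of killed stable integrals and the optimal exponent in the
Aleksandrov--Krylov estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a symmetric $\alpha$-stable process $Z$ in $\RR^d$, a bounded predictable
matrix process $A$ and an independent exponential time $\tau$, consider the
killed integral $V=\int_0^\tau A_s\,\di Z_s$. We ask for which $p$ the law of
$V$, weighted by $|\det A_\tau|^{\alpha/d}$, is a bounded functional on $L^p$.
For $\alpha=1$ we show that this holds for all such $A$ exactly when $p>d$, in
every dimension and for every nondegenerate spectral measure. The corresponding
range in space and time is $p>d+1$, and on the torus both endpoints are attained
for bounded initial densities. For $\alpha\in(1,2)$, independent coordinates and
diagonal $A$, we obtain the Brownian exponents $d$ and $d+1$. This yields
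Aleksandrov--Bakelman--Pucci estimates without uniform ellipticity, including one
with the optimal range of exponents for the fractional Monge--Amp\`ere operator
of order one. The proofs insert test functions, obtained from a dimension count
for polynomials, into the distributional equation for the law of $V$.
\end{abstract}

\section{Introduction}
Let $d\geq2$, let $Z$ be a symmetric $\alpha$-stable L\'evy process in $\RR^d$
that is not confined to a hyperplane, and let $A$ be a bounded predictable
process of $d\times d$ matrices. Given an independent exponential time $\tau$
with parameter $q>0$, set
\begin{equation}\label{eq-X}
X_t=X_0+\int_0^tA_s\,\di Z_s,\quad t\geq0,\qquad V=X_\tau.
\end{equation}
We call $V$ a \emph{killed stable integral}. Its law is $q$ times the occupation
measure of $X$ up to time $\tau$. Solutions of $\di X_t=a(X_{t-})\,\di Z_t$ with
bounded measurable $a$ are of the form \eqref{eq-X}. The problem considered here
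is to find the exponents $p$ for which
\begin{equation}\label{eq-problem}
\EE\int_0^\tau|\det A_t|^{\alpha/d}f(X_t)\,\di t\leq C\|f\|_{L^p(\RR^d)},
\quad f\geq0,
\end{equation}
where $C$ depends on $A$ only through its bound. For Brownian motion,
\eqref{eq-problem} holds with $p=d$, and its space-time version holds with
exponent $d+1$. These are Krylov's estimates \cite{Krylov76,Krylov80}, the
probabilistic counterparts of the Aleksandrov--Bakelman--Pucci (ABP) maximum
principle. They rest on the formula for the measure of the gradient image of a
convex function, which has no evident analogue for jump processes. Scaling gives
a first restriction on $p$.

\begin{example}\label{ex-cauchy}
Let $\alpha=1$, $A=I$ and $X_0=0$, and let $B_r$ be the centred ball of radius
$r$. Then $\int_0^r\PP(Z_t\in B_r)\,\di t=cr$ with $c>0$. If \eqref{eq-problem}
held for some $p\leq d$, the law of $V$ would have a density in $L^{d/(d-1)}$,
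and H\"older's inequality would give $\PP(V\in B_r)=o(r)$ as $r\downarrow0$.
Hence $p>d$ is necessary. In the same way, the sets $[0,r]\times B_r$ show that
the space-time exponent must exceed $d+1$.
\end{example}

Jumps can be added to a nondegenerate diffusion as a term of lower order, see
\cite{MouSwiech}, and estimates for stable equations on the line are given in
\cite{Kurenok}. Much less is available for pure jump operators in higher
dimensions. The substitute for the ABP estimate used by Caffarelli and Silvestre
\cite{CS} contains a Riemann sum of suprema of $f$ in place of an integral.
Guillen and Schwab \cite{GS} proved a bound by
$\|f\|_\infty^{1-\alpha/2}\|f\|_d^{\alpha/2}$ for the special kernels
$\langle a(x)y,y\rangle|y|^{-d-\alpha-2}$ and left larger classes open. On
indicator functions their bound corresponds to $p=2d/\alpha$. For kernels of the
same form, Kitano \cite{Kitano} removed the supremum norm when $\alpha$ is close
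to $2$. This class does not contain the generators of \eqref{eq-X}, even for
isotropic $Z$. In the negative direction, Jiang and Xu \cite{JX} recently
constructed an even kernel comparable to $|y|^{-d-\alpha}$ for which no finite
exponent works. Some structure of the jumps is therefore indispensable.

\medskip
In this paper we solve the problem for $\alpha=1$: the necessary conditions of
Example~\ref{ex-cauchy} are sufficient, for every $Z$ and every $A$. We also
prove \eqref{eq-problem} with $p=d$ for every $\alpha\in(1,2)$ when $Z$ has
independent coordinates and $A$ is diagonal. General matrices with $\alpha\neq1$
are not covered.

Our distributional equation is modelled on that of Behme, Lindner and Reker \cite{BLR} for
killed exponential functionals. They regard killing as a restart, which makes the
unknown law stationary, and they extract a density bound from the stationarity
equation on test functions alone. On the line this equation can be integrated
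twice. After nonnegative terms are discarded, there remains a bound for the
density multiplied by the diffusion coefficient \cite[Thm.~3.2, Thm.~5.3,
Cor.~5.5]{BLR}. Our bound has a similar form, with a determinant of the jump measure
in the role of the coefficient. Its proof rests on the
construction of one test function that works for all coefficients at once.

\medskip
Section~\ref{s2} introduces the two classes of operators, and Section~\ref{s3}
derives the distributional equation. The main results are stated in
Section~\ref{s4} and proved in Section~\ref{s5}. Section~\ref{s6} contains
applications and further examples on sharpness.

\section{Preliminaries}\label{s2}
Write $\delta u(x,y)=u(x+y)+u(x-y)-2u(x)$. We consider a set $\Theta$ of unit
vectors and, for each $\theta\in\Theta$, the generator $\Lambda_\theta$ of a
symmetric L\'evy process moving in direction $\theta$. There are two cases.
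\begin{itemize}
\item[(C)] \emph{The Cauchy case.} Here $\Theta=S^{d-1}$ and
\begin{equation}\label{eq-Lambda}
\Lambda_vu(x)=\frac1\pi\int_0^\infty\delta u(x,sv)\,\frac{\di s}{s^2},
\quad v\in\RR^d.
\end{equation}
This operator has symbol $-|\xi\cdot v|$, and $\Lambda_{cv}=|c|\Lambda_v$ for
$c\in\RR$.
\item[(D)] \emph{The diagonal case.} Here $\Theta=\{e_1,\dots,e_d\}$, and
$\Lambda_{e_i}$ acts on the $i$th variable as the generator of a symmetric real
L\'evy process $\eta^i$. We write $\EE\re^{\ri\xi\eta^i_t}=\re^{-t\psi_i(\xi)}$
and assume $\sum_{k\geq1}1/\psi_i(k)<\infty$. This holds for
$\psi_i(\xi)=|\xi|^{\alpha_i}$ with $\alpha_i\in(1,2]$.
\end{itemize}
Let $\cK$ be the set of finite positive measures on $\Theta$. For $\kappa\in\cK$
put $\|\kappa\|=\kappa(\Theta)$ and
\[
L_\kappa=\int\Lambda_\theta\,\kappa(\di\theta),\qquad
\det\kappa=\frac1{d!}\int|\det(\theta_1,\dots,\theta_d)|\,
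\kappa(\di\theta_1)\cdots\kappa(\di\theta_d).
\]
In case (C), the $L_\kappa$ are exactly the generators of the symmetric
$1$-stable processes. For $\kappa=\sum a_i\delta_{e_i}$ we have
$\det\kappa=a_1\cdots a_d$. In general $\det\kappa\leq\|\kappa\|^d$.

A finite exponent $p$ is called \emph{admissible} if $p>d$ in case (C), or
$p\geq d$ in case (D). We set $p^*=p(d+1)/d$, so that $p^*$ ranges over
$(d+1,\infty)$ or $[d+1,\infty)$, respectively. Unless stated otherwise,
constants $c,C>0$ depend only on $d$, $p$ and, in case (D), on the $\psi_i$. We
put $c_d=d!/|B_1|$.

\medskip
Functions on $\TT^d=(\RR/2\pi\ZZ)^d$ are identified with periodic functions on
$\RR^d$, and $\bar u$ denotes the mean of $u$ over $\TT^d$. A mollifier is a
smooth probability density with small support. The space $C_b^\infty$ consists of
the smooth functions that are bounded together with each derivative. A periodic
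function $u$ is \emph{$K$-semiconcave} if $u-K|x|^2/2$ is concave. By
periodicity in $y$, it then satisfies
\begin{equation}\label{eq-semi}
\delta u(x,y)\leq K\min\{|y|^2,d\pi^2\}.
\end{equation}
For such $u$, \eqref{eq-Lambda} defines an upper semicontinuous function with
values in $[-\infty,CK|v|]$. Whenever the $\Lambda_\theta u$ are defined, we set
\begin{equation}\label{eq-M}
\cM u(x)=\inf\frac{\prod_{i=1}^d(1+\Lambda_{\theta_i}u(x))^+}
{|\det(\theta_1,\dots,\theta_d)|},
\end{equation}
where the infimum is over all bases of $\RR^d$ contained in $\Theta$.

We use two classical facts from complex analysis. If $F$ is entire and bounded in
the upper half-plane, then
\begin{equation}\label{eq-poisson}
\log|F(\ri)|\leq\frac1\pi\int_\RR\frac{\log|F(s)|}{1+s^2}\,\di s.
\end{equation}
If $F$ is entire and $|F(z)|\leq\re^{\gamma|\mathrm{Im}\,z|}$ on $\CC$ for some
$\gamma\geq0$, then $|F'|\leq\gamma$ on $\RR$ (Bernstein's inequality). See
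\cite[Chs.~6 and 11]{Boas}.

\section{The distributional equation for killed integrals}\label{s3}
Let $X$ be an adapted c\`adl\`ag process in $\RR^d$, and let $(\kappa_t)$ be a
progressively measurable process in $\cK$ with
$\EE\int_0^T\|\kappa_t\|\,\di t<\infty$ for all $T$. We say that $X$ \emph{has
coefficients} $(\kappa_t)$ if
\begin{equation}\label{eq-dynkin}
\EE\varphi(T,X_T)-\EE\varphi(0,X_0)
=\EE\int_0^T(\partial_t+L_{\kappa_t})\varphi(t,X_t)\,\di t
\end{equation}
for all $T>0$ and $\varphi\in C_b^\infty([0,T]\times\RR^d)$. No Markov property
is assumed. By It\^o's formula, the process \eqref{eq-X} has coefficients in the
following two situations. If $Z$ has generator $L_\sigma$ as in case (C), then
\begin{equation}\label{eq-push}
\int g\,\di\kappa_t=\int|A_t\theta|\,
g\Big(\frac{A_t\theta}{|A_t\theta|}\Big)\sigma(\di\theta),\qquad
\det\kappa_t=|\det A_t|\det\sigma,
\end{equation}
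and $\det\sigma>0$ because $Z$ is not confined to a hyperplane. If $Z$ has
independent coordinates with exponents $|\xi|^{\alpha_i}$ and $A$ is diagonal,
then $\kappa_t=\sum_i|A_t^{ii}|^{\alpha_i}\delta_{e_i}$.

\begin{proposition}\label{prop-equation}
Let $X$ have coefficients $(\kappa_t)$, and let $\tau$ be an independent
exponential time with parameter $q>0$. Put $V=X_\tau$ and $\kappa=\kappa_\tau$,
and assume $\EE\|\kappa\|<\infty$. Then
\begin{equation}\label{eq-stat}
\EE\big[L_\kappa\varphi(V)+q(\varphi(X_0)-\varphi(V))\big]=0
\end{equation}
for every $\varphi\in C_b^\infty(\RR^d)$.
\end{proposition}

\begin{proof}
Integrate \eqref{eq-dynkin} against $q\re^{-qT}\di T$. By Fubini's theorem the
right-hand side becomes
$\int_0^\infty\re^{-qt}\,\EE L_{\kappa_t}\varphi(X_t)\,\di t
=q^{-1}\EE L_\kappa\varphi(V)$.
\end{proof}

Equation \eqref{eq-stat} expresses stationarity for the process that is restarted
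at rate $q$. For $X_0=0$, its second term is the killing term in the generator of
\cite[Thm.~3.2]{BLR}.

\section{Density estimates derived from the distributional equation}\label{s4}
The following theorem is our main result. Its first part applies to every
solution of \eqref{eq-stat}, whether or not it comes from a process.

\begin{theorem}\label{main}
Consider case \emph{(C)} or \emph{(D)}, and let $p$ be admissible.
\begin{itemize}
\item[(i)] Let $q>0$, let $V,X_0$ be random vectors, and let $\kappa$ be a random
element of $\cK$ with $\EE\|\kappa\|<\infty$. If \eqref{eq-stat} holds for all
$\varphi\in C_c^\infty(\RR^d)$, then, for all Borel $f\geq0$,
\begin{equation}\label{eq-main1}
\EE\big[(\det\kappa)^{1/d}f(V)\big]
\leq C\big(q+\EE\|\kappa\|\big)\|f\|_{L^p(\RR^d)}.
\end{equation}
\item[(ii)] If $X$ has coefficients $(\kappa_t)$, then, for all Borel $f\geq0$,
\begin{equation}\label{eq-main2}
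\EE\int_0^1(\det\kappa_t)^{\frac1{d+1}}f(t,X_t)\,\di t
\leq C\Big(1+\EE\int_0^1\|\kappa_t\|\,\di t\Big)
\|f\|_{L^{p^*}([0,1]\times\RR^d)}.
\end{equation}
\end{itemize}
\end{theorem}

In case (C) the endpoints are excluded by Example~\ref{ex-cauchy}. The next
result shows that this is caused by the concentration of the initial law.

\begin{theorem}\label{endpoint}
Consider case \emph{(C)}, and assume that the law of $X_0$ modulo $2\pi\ZZ^d$ has
a density bounded by $B$. Then the following hold for periodic Borel $f\geq0$,
with $C=C(d,B)$.
\begin{itemize}
\item[(i)] If $q\geq0$, $\EE\|\kappa\|<\infty$ and \eqref{eq-stat} holds for all
$\varphi\in C^\infty(\TT^d)$, then \eqref{eq-main1} holds with the norm
$\|f\|_{L^d(\TT^d)}$.
\item[(ii)] If $X$ has coefficients $(\kappa_t)$, then \eqref{eq-main2} holds
with the norm $\|f\|_{L^{d+1}([0,1]\times\TT^d)}$.
\end{itemize}
\end{theorem}

For the analytic form of the estimate, define
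\[
\cD u(x)=\inf\{L_\kappa u(x):\kappa\in\cK,\ \det\kappa=1\}.
\]
For a bounded lower semicontinuous $u$, we say that $\cD u\leq f$ in an open set
$\Omega$ if $\cD\varphi(x)\leq f(x)$ whenever $\varphi\in C_b^\infty(\RR^d)$ and
$u-\varphi$ has a global minimum at $x\in\Omega$. Viscosity supersolutions have
this property. So do bounded continuous functions $u\in C^2(\Omega)$ with
$L_{\kappa_x}u(x)\leq(\det\kappa_x)^{1/d}f(x)$ in $\Omega$, for an arbitrary
family $(\kappa_x)$ with $\det\kappa_x>0$.

\begin{theorem}[ABP estimate]\label{abp}
Consider case \emph{(C)} or \emph{(D)}, and let $p$ be admissible. Let
$\Omega\subset B_R$ be open and $0\leq f\in C(\overline\Omega)$. If $u$ is
bounded and lower semicontinuous, $u\geq0$ outside $\Omega$ and $\cD u\leq f$ in
$\Omega$, then
\[
-\inf u\leq C_R\|f\|_{L^p(\Omega)},
\]
where $C_R$ depends in addition on $R$. In case \emph{(C)} one can take
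$C_R=CR^{1-d/p}$.
\end{theorem}

We outline the argument. All three theorems follow from the existence of a
function $w$ and a number $\lambda$, both controlled by a norm of $f$, such that
\begin{equation}\label{eq-sub}
r\,\partial_tw+L_\kappa w+\lambda\|\kappa\|
\geq(r\det\kappa)^{\frac1{d+1}}f\qquad\text{for all }r\geq0,\ \kappa\in\cK.
\end{equation}
A Bellman equation provides a candidate, and the difficulty is to bound its size.
This is done by an integral inequality for $\cM$, which takes the place of the
gradient image formula. To prove it, we select an extremal set of interpolation
conditions for a space of polynomials or rational functions whose dimension is of
order $n^d$. We then show that the density of these conditions is at most
$Cn^d\cM u$.

\begin{remark}\label{rem-credit}
The use of a common subsolution for all coefficients goes back to Krylov
\cite{Krylov76}. Lemma~\ref{lem-fekete} adapts ideas from pluripotential theory:
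local Morse inequalities \cite{Berman}, weighted Fekete points \cite{BBW}, and
the description of Monge--Amp\`ere measures on $\RR^d\subset\CC^d$ by volumes of
convex bodies \cite{BT}. The space in Lemma~\ref{lem-graph} is an elementary
version of a linear system on a curve degenerating to a graph, cf.\ \cite{Baker}.
Lemma~\ref{lem-osc} uses the argument of Brezis and Merle \cite{BM}, and
Lemma~\ref{lem-bounded} is in the spirit of Ko{\l}odziej's estimate
\cite{Kolodziej}. In case (C), the test function plays the part of Guth's
hypersurface of large visibility \cite{Guth}, see Example~\ref{ex-kakeya}. The
proofs below do not assume any of these results.
\end{remark}

\section{Proofs for Section~\ref{s4}}\label{s5}
We begin with the inequality for $\cM$, first in case (C) and then in a discrete
form suited to case (D).

\begin{lemma}\label{lem-fekete}
In case \emph{(C)}, let $u_0\leq u_1\leq\dots\leq u_m=0$ be semiconcave functions
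on $\TT^d$. Then
\begin{equation}\label{eq-energy}
-\bar u_0\leq c_d\sum_{k=0}^{m-1}\int_{\TT^d}(u_{k+1}-u_k)\,\cM u_k\,\di x.
\end{equation}
\end{lemma}

\begin{proof}
For $n\in\NN$, let $\xi_1,\dots,\xi_N$ be the points of $\ZZ^d$ with
$|\xi_l|\leq n$, so that $N\sim|B_1|n^d$. Put
$D(x_1,\dots,x_N)=\det(\re^{\ri\xi_l\cdot x_j})_{l,j}$. For a $K$-semiconcave $u$
define
\[
\cE_n(u)=\frac1N\min_{x_1,\dots,x_N\in\TT^d}
\Big(\sum_{j=1}^Nu(x_j)-\frac1n\log|D(x_1,\dots,x_N)|\Big).
\]
Fix a minimiser for each $n$. We call its points, which are distinct, the nodes,
and we denote their empirical distribution by $\nu_n[u]$. The first three steps
show that every weak limit point $\nu$ of $\nu_n[u]$ satisfies
\begin{equation}\label{eq-density}
\nu(\di x)\leq c_d\,\cM u(x)\,\di x.
\end{equation}

\emph{Step 1: Lagrange polynomials.} Let $x_j$ be a node. Replacing $x_j$ by $x$
in $D$ and dividing by $D(x_1,\dots,x_N)$ gives a trigonometric polynomial $P(x)$
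with frequencies $\xi_l$. It equals $1$ at $x_j$ and vanishes at the other nodes.
By minimality, $|P(x)|\leq\re^{n(u(x)-u(x_j))}$ on $\RR^d$. For $x,v\in\RR^d$,
the entire function $z\mapsto\re^{\ri|v|z}P(x+zv/n)$ has nonnegative frequencies,
so it is bounded in the upper half-plane. From \eqref{eq-poisson} and a change of
variables we obtain
\begin{equation}\label{eq-growth}
\log|P(x+\ri v/n)|\leq n\big(u(x)-u(x_j)\big)+|v|
+\frac1\pi\int_0^\infty\frac{\delta u(x,sv)}{n^{-2}+s^2}\,\di s.
\end{equation}

\emph{Step 2: Separation of the nodes.} Fix a point $a$ and a basis
$\theta_1,\dots,\theta_d$ of unit vectors. Put
$h_i=(1+\Lambda_{\theta_i}u(a))^+$, choose $\gamma_i>h_i$, and let
\[
\Sigma=\Big\{\sum_is_i\theta_i:\sum_i\gamma_i|s_i|\leq1\Big\}.
\]
We claim that $a$ has a neighbourhood $U$ such that, for large $n$, no two
distinct nodes in $U$ differ by an element of $\Sigma/n$. Otherwise, along a
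subsequence, there are distinct nodes $a_n,a_n'\to a$ with
$n(a_n'-a_n)\to z\in\Sigma$. Let $P_n$ be the Lagrange polynomial of $a_n$. By
semiconcavity there is $b_n\in\RR^d$ with
$u(a_n+y)\leq u(a_n)+b_n\cdot y+K|y|^2/2$ for all $y$. Set
\[
F_n(\zeta)=P_n(a_n+\zeta/n)\,\re^{-b_n\cdot\zeta},\quad\zeta\in\CC^d.
\]
For $y,v\in\RR^d$, \eqref{eq-growth} gives
\[
\log|F_n(y+\ri v)|\leq\frac{K|y|^2}{2n}+|v|
+\frac1\pi\int_0^\infty\frac{\delta u(a_n+y/n,sv)}{n^{-2}+s^2}\,\di s.
\]
By \eqref{eq-semi}, the integrand is at most $K\min\{|v|^2,d\pi^2s^{-2}\}$. Hence
the $F_n$ are locally uniformly bounded, and a subsequence converges locally
uniformly to an entire function $F$ with $F(0)=1$ and $F(z)=0$. Fatou's lemma
yields
\[
|F(y+\ri v)|\leq\exp\big(|v|+\Lambda_vu(a)\big).
\]
In particular, $|F(y+\zeta\theta_i)|\leq\re^{h_i|\mathrm{Im}\,\zeta|}$ for
$y\in\RR^d$ and $\zeta\in\CC$. By Bernstein's inequality,
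$|\partial_{\theta_i}F|\leq h_i$ on $\RR^d$. Writing $z=\sum s_i\theta_i$, we
reach the contradiction $1=|F(z)-F(0)|\leq\sum h_i|s_i|<1$.

\emph{Step 3: Counting.} For large $n$, the sets $x_j+\Sigma/(2n)$ with
$x_j\in U$ are disjoint by Step 2. Each has volume
$|\det(\theta_1,\dots,\theta_d)|/(d!\,n^d\prod\gamma_i)$. Every open cube
$Q\subset U$ therefore satisfies
\[
\nu(Q)\leq c_d\,\frac{\gamma_1\cdots\gamma_d}
{|\det(\theta_1,\dots,\theta_d)|}\,|Q|.
\]
As $a$ was arbitrary, $\nu$ is absolutely continuous. Optimising over the
$\theta_i$ and $\gamma_i$ shows that its density is at most $c_d\cM u(a)$ at
every Lebesgue point $a$. This proves \eqref{eq-density}.

\emph{Step 4: Summation.} Using the nodes of $u_k$ as competitors for $u_{k+1}$,
we get
\[
\cE_n(u_{k+1})-\cE_n(u_k)\leq\int(u_{k+1}-u_k)\,\di\nu_n[u_k].
\]
The quantity $|D|$ is invariant under a common translation of all points. Using
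the translated nodes of the zero function as competitors for $u_0$, and averaging
over the translation, gives $\cE_n(u_0)\leq\cE_n(0)+\bar u_0$. Thus
$-\bar u_0\leq\sum_k\int(u_{k+1}-u_k)\,\di\nu_n[u_k]$. We pass to the limit along
a subsequence and apply \eqref{eq-density}.
\end{proof}

\begin{lemma}\label{lem-graph}
Let $(S_i,E_i)$, $1\leq i\leq d$, be finite undirected multigraphs without loops,
let $b>0$, and put $S=S_1\times\dots\times S_d$. For $x\in S$ and an edge
$e\in E_i$ at $x_i$, let $x^e$ be obtained by replacing $x_i$ with the other
endpoint of $e$. Set
\[
\Delta_iu(x)=\frac1b\sum_{e\in E_i,\ e\ni x_i}\big(u(x^e)-u(x)\big).
\]
Then all functions $u_0\leq\dots\leq u_m=0$ on $S$ satisfy
\[
-\sum_{x\in S}u_0(x)\leq\sum_{k=0}^{m-1}\sum_{x\in S}(u_{k+1}-u_k)(x)
\prod_{i=1}^d\big(1+\Delta_iu_k(x)\big)^+.
\]
\end{lemma}

\begin{proof}
Let $\KK=\CC(\varpi)$ be the field of rational functions in an indeterminate
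$\varpi$, with the absolute value $|g|=\re^{-\mathrm{ord}_0g}$. For a
finite-dimensional complex vector space $R$, the norm of an element of
$\KK\otimes R$ is the largest absolute value of its coordinates in a basis of
$R$. It does not depend on the basis and is not increased by complex linear maps.
An element of norm at most $1$ can be evaluated at $\varpi=0$, and the value is
zero if the norm is less than $1$.

\emph{Step 1: A space of functions.} Fix a large $n\in\NN$, an integer
$H\geq n\|u_0\|_\infty/b$, and distinct complex numbers $z_e$ indexed by the
edges. For a vertex $a\in S_i$ of degree $m_a$, let
\[
R_a=\Big\{P(z)\prod_{e\ni a}(z-z_e)^{-H}:P\in\CC[z],\ \deg P<n+Hm_a\Big\}.
\]
Let $c_{e,l}$ be the linear functional that gives the Laurent coefficient of
$(z-z_e)^{-l}$ at $z_e$. Define $W_i\subset\bigoplus_{a\in S_i}\KK\otimes R_a$ by
the conditions
\begin{equation}\label{eq-glue}
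c_{e,l}F_a=\varpi^l\,c_{e,-l}F_{a'},\qquad|l|\leq H,
\end{equation}
for every edge $e\in E_i$ with endpoints $a,a'$. Exchanging $a$ and $a'$ gives
the same $2H+1$ conditions. Hence
\[
\dim W_i\geq n|S_i|+2H|E_i|-(2H+1)|E_i|=n|S_i|-|E_i|.
\]
The tensor product $W=W_1\otimes\dots\otimes W_d$ over $\KK$ has dimension
$N\geq(1-o(1))n^d|S|$. It is a subspace of $\bigoplus_{x\in S}\KK\otimes R_x$,
where $R_x=R_{x_1}\otimes\dots\otimes R_{x_d}$. Its elements satisfy
\eqref{eq-glue} with $F_x,F_{x^e}$ in place of $F_a,F_{a'}$, where the
functionals act on the $i$th factor.

\emph{Step 2: Extremal coordinates.} Choose a basis of each $R_x$, indexed by
disjoint sets $I_x$, and write $x(j)=x$ for $j\in I_x$. The coordinates of a
basis of $W$ form a matrix of rank $N$. Let $D_J$ be its minor on a set $J$ of
$N$ indices. For $u\in\{u_0,\dots,u_m\}$ put
\[
\cE_n(u)=\frac1N\min_J\Big(\sum_{j\in J}u(x(j))-\frac bn\log|D_J|\Big).
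\]
Fix a minimiser $J$ and define the probability $\nu_n[u](x)=|J\cap I_x|/N$ on
$S$.

Fix $x\in S$. For $j\in J\cap I_x$, let $F^j\in W$ have coordinate $1$ at $j$ and
$0$ on $J\setminus\{j\}$. By Cramer's rule and minimality,
\[
\|F^j_y\|\leq\exp\big(n(u(y)-u(x))/b\big),\quad y\in S.
\]
In particular, the values $G^j\in R_x$ of $F^j_x$ at $\varpi=0$ exist. They are
linearly independent, since their coordinates on $J\cap I_x$ form the identity
matrix. For an edge $e$ at $x_i$ put $s_e=n(u(x^e)-u(x))/b\in[-H,H]$. By
\eqref{eq-glue}, $\|c_{e,l}F^j_x\|\leq\re^{s_e-l}$. Hence $c_{e,l}G^j=0$ for
$s_e<l\leq H$.

On $R_{x_i}$, the vanishing of these functionals for all $e\ni x_i$ means that
$P$ has a zero of order at least $H-\lfloor s_e\rfloor$ at each $z_e$. This
defines a subspace $R_i'$ of dimension
\[
\Big(n+\sum_{e\ni x_i}\lfloor s_e\rfloor\Big)^+
\leq n\big(1+\Delta_iu(x)\big)^+.
\]
All $G^j$ lie in $R_1'\otimes\dots\otimes R_d'$, and so
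\begin{equation}\label{eq-count}
\nu_n[u](x)\leq\frac{1+o(1)}{|S|}\prod_{i=1}^d\big(1+\Delta_iu(x)\big)^+.
\end{equation}

\emph{Step 3: Summation.} As before,
$\cE_n(u')-\cE_n(u)\leq\int(u'-u)\,\di\nu_n[u]$. Summing along the cycle
$u_0,u_1,\dots,u_m,u_0$ gives
\[
-\int u_0\,\di\nu_n[0]\leq\sum_{k=0}^{m-1}\int(u_{k+1}-u_k)\,\di\nu_n[u_k].
\]
By \eqref{eq-count}, the probability $\nu_n[0]$ tends to the uniform distribution
as $n\to\infty$. Applying \eqref{eq-count} on the right-hand side finishes the
proof.
\end{proof}

\begin{lemma}\label{lem-osc}
Let $\lambda>0$, and let $u\in C^\infty(\TT^d)$ satisfy
$\Lambda_{e_i}u\geq-\lambda$ for all $i$. In case \emph{(D)} we have
$|u-\bar u|\leq C\lambda$. In case \emph{(C)} we have
\[
u\leq\bar u+C\lambda,\qquad\|u-\bar u\|_{L^1(\TT^d)}\leq C\lambda,\qquad
\int_{\TT^d}\re^{(\bar u-u)/(4\lambda)}\,\di x\leq C.
\]
\end{lemma}

\begin{proof}
Consider one variable first. The function $g=\lambda+\Lambda u$ is nonnegative
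with mean $\lambda$, so its Fourier coefficients are bounded by $\lambda$. In
case (D) this gives $|u-\bar u|\leq2\lambda\sum_{k\geq1}1/\psi_i(k)$. In case
(C), the expansion $\log|2\sin(x/2)|=-\sum_{k\geq1}k^{-1}\cos kx$ gives
\[
u(x)-\bar u=2\lambda\int_\TT\log\Big|2\sin\frac{x-y}2\Big|\,
\frac{g(y)\,\di y}{2\pi\lambda}.
\]
Thus $u-\bar u\leq2\lambda\log2$, and Jensen's inequality shows that
\[
\int_\TT\re^{(\bar u-u)/(4\lambda)}\,\di x
\leq\int_\TT|2\sin(x/2)|^{-1/2}\,\di x<\infty.
\]
Averaging over one variable preserves the hypothesis in the others, so these
bounds can be applied to one variable after another. The $L^1$ bound follows from
the upper bound, because $u-\bar u$ has mean zero.
\end{proof}

Denote by $\cS(\lambda,f)$ the set of $w\in C^\infty(\RR\times\TT^d)$ that
satisfy \eqref{eq-sub} everywhere. Taking $r=0$ shows that
$\Lambda_\theta w\geq-\lambda$ for such $w$, so Lemma~\ref{lem-osc} applies to
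$w(t,\cdot)$. Inequality \eqref{eq-sub} is linear in $(w,\lambda,f)$. It is
therefore preserved by sums, positive multiples and mollification. For smooth
convex $\chi$ we also have
\begin{equation}\label{eq-convex}
L_\kappa\chi(w)\geq\chi'(w)L_\kappa w.
\end{equation}
Hence, if $0\leq\chi'\leq1$ and $w\in\cS(\lambda,f)$, then
$\chi(w)\in\cS(\lambda,\chi'(w)f)$.

\begin{lemma}\label{lem-core}
Let $0\leq f\in C_c(\RR\times\TT^d)$ and $I>\iint f^{d+1}$. Then there is
$w\in\cS(1,f)$ with $w\leq0$ and $\bar w(t)\geq-c_dI$ for all $t$. Consequently,
for every $\lambda>\|f\|_{d+1}$ there is $w\in\cS(\lambda,f)$ with $w\leq0$ and
$\bar w(t)\geq-c_d\lambda$.
\end{lemma}

\begin{proof}
The second assertion follows by applying the first to $f/\lambda$ with $I=1$. For
the first, choose $0\leq g\in C_c^\infty(\RR\times\TT^d)$ and a mollifier $\rho$
such that $\iint g^{d+1}<I$ and $g*\rho\geq f$.

\emph{Step 1: An approximate Bellman equation.} We approximate $\Lambda_\theta$
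by generators $\Lambda^\eps_\theta$ of symmetric compound Poisson processes, so
that $\Lambda_\theta^\eps\varphi\to\Lambda_\theta\varphi$ uniformly for smooth
periodic $\varphi$ as $\eps\to0$. In case (C) we restrict \eqref{eq-Lambda} to
$s>\eps$. In case (D) we take $2\pi/\eps\in\NN$ and use finitely many jump sizes
in $\eps\ZZ$ with rational rates. This is possible by discretising the L\'evy
measure and replacing a Gaussian part by a second difference. Define
$L^\eps_\kappa$ and $\cM^\eps$ accordingly.

Let $\kappa^0=0,\kappa^1,\kappa^2,\dots$ be a weakly dense sequence of finitely
supported measures in $\cK$. Fix $l\in\NN$ and consider, on $[-l,l]\times\TT^d$,
\begin{equation}\label{eq-bellman}
\partial_tw=G^\eps(t,w):=\max_{0\leq j\leq l}
\Big((\det\kappa^j)^{\frac1{d+1}}g(t,\cdot)-\|\kappa^j\|
-L^\eps_{\kappa^j}w\Big),\qquad w(l)=0.
\end{equation}
For large $\beta$, each operator $\beta+L^\eps_{\kappa^j}$ is the convolution
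with a positive measure of mass $\beta$. Equation \eqref{eq-bellman} is
equivalent to
\[
w(t)=\int_t^l\re^{-\beta(s-t)}\min_{0\leq j\leq l}
\Big((\beta+L^\eps_{\kappa^j})w(s)+\|\kappa^j\|
-(\det\kappa^j)^{\frac1{d+1}}g(s)\Big)\di s.
\]
The right-hand side is a contraction of $C([-l,l]\times\TT^d)$, so there is a
solution $w\in C^1([-l,l];C(\TT^d))$. Choose $K$, independently of $\eps$, such
that all functions $-(\det\kappa^j)^{1/(d+1)}g(s)$ with $j\leq l$ are
$K$-semiconcave. Minima preserve semiconcavity, and
\[
\int_t^l\re^{-\beta(s-t)}\big(\beta K(l-s)+K\big)\di s=K(l-t).
\]
Hence the contraction preserves the closed set of functions for which each $w(t)$
is $K(l-t)$-semiconcave, and the solution belongs to this set. Since
$\kappa^0=0$, we also have $\partial_tw\geq0$ and $w\leq0$.

\emph{Step 2: A pointwise bound.} Let $G$ be defined like $G^\eps$, with $L$ in
place of $L^\eps$. In case (C) we claim that
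\begin{equation}\label{eq-GM}
G(t,w)\,\cM w\leq g^{d+1}\qquad\text{wherever }\cM w>0.
\end{equation}
At such a point, $1+\Lambda_\theta w>0$ for all $\theta\in\Theta$. We may assume
$G>0$. Let $\kappa$ attain the maximum, and put
$h=\int(1+\Lambda_\theta w)\,\kappa(\di\theta)\geq0$. Then
$G+h=(\det\kappa)^{1/(d+1)}g$, so $\det\kappa>0$. Integrating the inequality
$\cM w\,|\det(\theta_1,\dots,\theta_d)|\leq\prod(1+\Lambda_{\theta_i}w)$ against
$\kappa^{\otimes d}$ gives $\cM w\det\kappa\leq h^d$. Therefore
\[
G\,\cM w\,\det\kappa\leq Gh^d\leq(G+h)^{d+1}=g^{d+1}\det\kappa,
\]
which proves \eqref{eq-GM}. In case (D), the same argument gives
$G^\eps\cM^\eps w\leq g^{d+1}$.

\emph{Step 3: The mean of $w$.} Let $-l=t_0<\dots<t_m=l$ be equidistant, and put
$u_k=w(t_k)$. In case (C), the function $\delta u_k(\cdot,y)$ has mean zero and
is at most $2lK|y|^2$. So the mean of its absolute value is at most $4lK|y|^2$.
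It follows that
$\|\Lambda_\theta u_k-\Lambda^\eps_\theta u_k\|_{L^1}\leq C'\eps$, where
constants $C'$ may depend on $l$ and $g$ but not on $\eps$, $k$ or $m$. Moreover
$\cM u_k\leq C'$ by \eqref{eq-semi}. Thus \eqref{eq-GM} yields
\[
\int_{\TT^d}\partial_tw(t_k)\,\cM u_k\,\di x
\leq\int_{\TT^d}g(t_k)^{d+1}\,\di x+C'\eps.
\]
We apply Lemma~\ref{lem-fekete} and let $m\to\infty$. As $\partial_tw$ is
uniformly continuous, we obtain
\begin{equation}\label{eq-mean}
-\bar w(-l)\leq c_d\iint g^{d+1}+C'\eps.
\end{equation}
In case (D), the operators $\Lambda^\eps_{e_i}$ act on each coset of $\eps\ZZ^d$
in $\TT^d$ as the operators $\Delta_i$ of Lemma~\ref{lem-graph}, with $b$ a
common denominator of the rates. Averaging that lemma over the cosets gives
\eqref{eq-energy} with $\cM^\eps$ in place of $\cM$ and with the constant
$(2\pi)^{-d}\leq c_d$. For fixed $\eps$ the function $\cM^\eps w$ is bounded, so
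Step 2 gives \eqref{eq-mean} again.

\emph{Step 4: The limit.} Choose $\eps_l\to0$ so fast that the corresponding
solutions $w_l$ satisfy $\bar w_l(-l)\geq-c_dI$. By monotonicity,
$\bar w_l(t)\geq-c_dI$ for $|t|\leq l$. A subsequence of the nonpositive measures
$w_l\,\di t\,\di x$ converges vaguely to some $\omega$. Put $w=\omega*\rho$. Then
$w$ is smooth, $w\leq0$ and $\bar w(t)\geq-c_dI$. For $l\geq j$,
\eqref{eq-bellman} gives
\[
\partial_tw_l+L^{\eps_l}_{\kappa^j}w_l+\|\kappa^j\|
\geq(\det\kappa^j)^{\frac1{d+1}}g.
\]
Convolve this with $\rho$, move the operators onto $\rho$, and let $l\to\infty$.
This proves \eqref{eq-sub} for $\lambda=r=1$ and $\kappa=\kappa^j$, and by
continuity for all $\kappa\in\cK$. Replacing $\kappa$ by $\kappa/r$ gives the
case $r>0$, and $r=0$ follows in the limit.
\end{proof}

\begin{lemma}\label{lem-bounded}
Let $p$ be admissible, and let $0\leq f\in C_c((-1,2)\times\TT^d)$ satisfy
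$\|f\|_{p^*}<1$. Then there is $w\in\cS(C_0,f)$ with $-C_0\leq w\leq0$, where
$C_0$ does not depend on $f$.
\end{lemma}

\begin{proof}
In case (D) this follows from H\"older's inequality and Lemmas~\ref{lem-core} and
\ref{lem-osc}. In case (C), the same lemmas give a constant $C_1\geq3(2\pi)^d$
such that every function supplied by the second assertion of Lemma~\ref{lem-core}
satisfies
\begin{equation}\label{eq-exp}
\int_{-1}^2\int_{\TT^d}\re^{-w/(4\lambda)}\,\di x\,\di t\leq C_1.
\end{equation}
Choose $0\leq f_0\in C_c((-1,2)\times\TT^d)$ with $\|f_0\|_{p^*}<1$, and a
mollifier $\rho$ such that $f_0*\rho>f$ on the support of $f$. Put
\[
\gamma=\frac1{d+1}-\frac1{p^*}>0,\qquad\lambda_k=(C_1\re^{-k})^\gamma,\qquad
T_k=4(k+1)\lambda_k.
\]
Suppose that $f_k$ is continuous, $0\leq f_k\leq f_0$ and
$|\{f_k>0\}|\leq C_1\re^{-k}$, as is the case for $k=0$. Then
$\|f_k\|_{d+1}<\lambda_k$ by H\"older's inequality. Take
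$w_k\in\cS(\lambda_k,f_k)$ from Lemma~\ref{lem-core}. Let $\chi_k\geq-2T_k$ be
smooth, convex and nondecreasing, with $\chi_k(s)=s$ for $s\geq-T_k$. Define
\[
f_{k+1}=\big(1-\chi_k'(w_k)\big)f_k.
\]
This function vanishes where $w_k\geq-T_k$, so \eqref{eq-exp} gives
$|\{f_{k+1}>0\}|\leq C_1\re^{-k-1}$, and the construction continues. By
\eqref{eq-convex}, $\chi_k(w_k)\in\cS(\lambda_k,f_k-f_{k+1})$. With
$C_0=2\sum_kT_k<\infty$ we obtain
\[
v_m:=\sum_{k<m}\chi_k(w_k)\in\cS(C_0,f_0-f_m),\qquad-C_0\leq v_m\leq0.
\]
Since $f_m\to0$ in $L^1$, we have $f_m*\rho\to0$ uniformly. Hence
$(f_0-f_m)*\rho\geq f$ for large $m$, and we can take $w=v_m*\rho$.
\end{proof}

To remove the time variable we use an elementary observation. For every $M>0$
there is $c(M,d)>0$ such that, for $h\in\RR$ and $a,f\geq0$,
\begin{equation}\label{eq-remove}
Mr+h\geq(ra)^{\frac1{d+1}}f^{\frac d{d+1}}\ \text{ for all }r\geq0
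\quad\Longrightarrow\quad h\geq c(M,d)\,a^{1/d}f.
\end{equation}
Indeed, $r=s\,a^{1/d}f$ gives $h\geq(s^{1/(d+1)}-Ms)a^{1/d}f$, and the bracket is
positive for small $s$.

\begin{lemma}\label{lem-test}
Let $p$ be admissible.
\begin{itemize}
\item[(i)] For $0\leq f\in C_c([0,1]\times\RR^d)$ and $\lambda=C\|f\|_{p^*}$,
there is $w\in C_c^\infty([0,1]\times\RR^d)$ with $0\leq w\leq\lambda$ that
satisfies \eqref{eq-sub}.
\item[(ii)] For $0\leq f\in C_c(\RR^d)$ and $\lambda=C\|f\|_p$, there is
$w\in C_c^\infty(\RR^d)$ with $0\leq w\leq\lambda$ and
\[
L_\kappa w+\lambda\|\kappa\|\geq(\det\kappa)^{1/d}f
\qquad\text{for all }\kappa\in\cK.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By homogeneity we may assume $\|f\|_{p^*}=1/2$. Extend $f$ to a nonnegative
function in $C_c((-1,2)\times\RR^d)$ of norm less than $1$. Using a partition of
unity, write it as a finite sum of functions $f_j\geq0$, $j\in\ZZ^d$, where $f_j$
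has spatial support in $Q_j=j+[-1,1]^d$. Let $w_j$ be given by
Lemma~\ref{lem-bounded} for the periodic extension of $f_j$.

Put $Q_j'=j+(-2,2)^d$. Let $\zeta_j\in C_c^\infty(Q_j')$ be translates of one
function, with $0\leq\zeta_j\leq1$ and $\zeta_j=1$ on $Q_j$. Let $\chi$ be smooth
and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[C_0,\infty)$.
Define
\[
v_j=\chi(w_j+2C_0\zeta_j).
\]
Then $0\leq v_j\leq2C_0$. Both $v_j$ and $\chi'(w_j+2C_0\zeta_j)$ vanish where
$\zeta_j=0$, and the latter equals $1$ on $Q_j$. Since
$|L_\kappa\zeta_j|\leq C\|\kappa\|$, \eqref{eq-convex} gives
\[
r\,\partial_tv_j+L_\kappa v_j
\geq(r\det\kappa)^{\frac1{d+1}}f_j-C\|\kappa\|\mathbf 1_{Q_j'}.
\]
Each point lies in at most $4^d$ of the cubes $Q_j'$, so $w=\sum_jv_j$ has the
required properties.

(ii) Assume $\|f\|_p=1$. The function $f(x)^{d/(d+1)}$ has norm $1$ in
$L^{p^*}([0,1]\times\RR^d)$. Let $v$ be the function that (i) assigns to it, and
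put $w=\int_0^1v(t,\cdot)\,\di t$. Integrating \eqref{eq-sub} over $t$ gives
\[
Cr+L_\kappa w+C\|\kappa\|\geq(r\det\kappa)^{\frac1{d+1}}f^{\frac d{d+1}}.
\]
By \eqref{eq-remove}, a constant multiple of $w$ is as claimed.
\end{proof}

We can now prove the theorems of Section~\ref{s4}.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f\geq0$ be continuous with compact support. Inserting the test function of
Lemma~\ref{lem-test}(ii) into \eqref{eq-stat}, we find
\[
\EE\big[(\det\kappa)^{1/d}f(V)\big]
\leq\lambda\EE\|\kappa\|+q\,\EE[w(V)-w(X_0)]
\leq\lambda\big(\EE\|\kappa\|+q\big).
\]
This is \eqref{eq-main1}. In the same way, Lemma~\ref{lem-test}(i) with $r=1$ and
\eqref{eq-dynkin} give \eqref{eq-main2}. In both estimates the left-hand side is
the integral of $f$ against a finite measure. By duality, this measure has a
density in the conjugate Lebesgue space, with the corresponding bound on its
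norm. The estimates therefore extend to Borel functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{endpoint}]
Again it suffices to consider continuous $f$.

(ii) Let $\lambda>\|f\|_{d+1}$. Extend $f$ to a nonnegative function in
$C_c(\RR\times\TT^d)$ that still satisfies this bound, and take
$w\in\cS(\lambda,f)$ from Lemma~\ref{lem-core}. Then
\[
\EE[w(1,X_1)-w(0,X_0)]\leq B\int_{\TT^d}|w(0,x)|\,\di x\leq CB\lambda,
\]
and the claim follows from \eqref{eq-dynkin} and \eqref{eq-sub}.

(i) Let $\|f\|_d<1$. Choose $\eps>0$ such that $g=f^{d/(d+1)}+\eps$ satisfies
$\int g^{d+1}<1$, and a mollifier $\rho$ on $\TT^d$ with
$g*\rho\geq f^{d/(d+1)}$. For $T>0$, let $\zeta$ be continuous with
$\mathbf 1_{[0,T]}\leq\zeta\leq\mathbf 1_{[-T,2T]}$. Apply Lemma~\ref{lem-core}
to $\zeta(t)g(x)$ with $I=3T$, and let $v$ be the spatial convolution of the
resulting function with $\rho$. By the $L^1$ bound of Lemma~\ref{lem-osc},
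\[
v(T,x)-v(0,x)\leq-v(0,x)\leq3c_dT+C\|\rho\|_\infty\leq4c_dT
\]
if $T$ is large. Put $w=T^{-1}\int_0^T(v(t,\cdot)-\bar v(t))\,\di t$. Averaging
\eqref{eq-sub} over $[0,T]$ and using \eqref{eq-remove} with $M=4c_d$, we get
\[
L_\kappa w+\|\kappa\|\geq c\,(\det\kappa)^{1/d}f
\qquad\text{for all }\kappa\in\cK.
\]
Since $\bar w=0$, Lemma~\ref{lem-osc} gives $w\leq C$ and $\|w\|_{L^1}\leq C$.
Hence $\EE[w(V)-w(X_0)]\leq C(1+B)$, and \eqref{eq-stat} yields the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abp}]
Let $\Phi$ be smooth and nondecreasing on $[0,\infty)$, equal to the identity on
$[0,4R^2]$ and constant near infinity. Put $h(x)=\Phi(|x|^2)$, and let
$x\in B_R$. If both points $x\pm y$ lie in $B_{2R}$, then $\delta h(x,y)=2|y|^2$.
Otherwise $\delta h(x,y)\geq2R^2$. Hence there is $c_R>0$ with
$\Lambda_\theta h\geq c_R$ on $B_R$ for all $\theta\in\Theta$.

Let $\eps>0$. The set $\{u\leq-\eps\}$ is a compact subset of $\Omega$. Choose
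$0\leq g\in C_c(\Omega)$ with $g>f$ on this set and
$\|g\|_p\leq\|f\|_{L^p(\Omega)}+\eps$. Let $w$ and $\lambda$ be given by
Lemma~\ref{lem-test}(ii) for $g$, and put $\varphi=w+\lambda h/c_R$. Then
$0\leq\varphi\leq C_R\|g\|_p$, and $\cD\varphi\geq g$ on $B_R$.

Suppose that $\inf(u-\varphi)<-\eps-\sup\varphi$. Then the infimum is attained at
a point $x$ with $u(x)\leq-\eps$. At this point
$g(x)\leq\cD\varphi(x)\leq f(x)$, a contradiction. Thus
$u\geq-\eps-\sup\varphi$, and we let $\eps\to0$. In case (C), the dependence on
$R$ follows by scaling.
\end{proof}

\section{Applications and Examples}\label{s6}
We first return to the problem of the introduction.

\begin{corollary}\label{cor-problem}
Let $X$ and $V$ be given by \eqref{eq-X}.
\begin{itemize}
\item[(i)] Let $\alpha=1$ and $1\leq p<\infty$. Then \eqref{eq-problem} holds for
all bounded $A$ and all $X_0$ if and only if $p>d$. If $|\det A_t|$ is bounded
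away from zero, then $V$ has a density in $L^s(\RR^d)$ for every
$1\leq s<d/(d-1)$.
\item[(ii)] Let $\alpha\in(1,2)$, let $Z$ have independent coordinates, and let
$A$ be diagonal. Then \eqref{eq-problem} holds with $p=d$. If $|\det A_t|$ is
bounded away from zero, then $V$ has a density in $L^{d/(d-1)}(\RR^d)$.
\end{itemize}
The constants in \eqref{eq-problem} depend only on $p$, $q$, the law of $Z$ and
the bound on $A$.
\end{corollary}

\begin{proof}
By Section~\ref{s3}, the left-hand side of \eqref{eq-problem} is a constant
multiple of $\EE[(\det\kappa_\tau)^{1/d}f(V)]$, and $\|\kappa_\tau\|$ is bounded.
Apply Proposition~\ref{prop-equation} and Theorem~\ref{main}(i). Necessity in (i)
is Example~\ref{ex-cauchy}.
\end{proof}

\begin{example}
The fractional Monge--Amp\`ere operator of Caffarelli and Charro \cite{CC} of
order one is, up to normalisation,
\[
\cD_{1/2}u(x)=\inf_{A=A^\top>0,\ \det A=1}\int_{\RR^d}
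\frac{\delta u(x,y)}{|A^{-1}y|^{d+1}}\,\di y.
\]
By \eqref{eq-push}, the operators in this infimum are of the form $L_\kappa$ with
one common value of $\det\kappa$. Hence $\cD\varphi\leq C\cD_{1/2}\varphi$.
Theorem~\ref{abp} shows that a bounded supersolution of $\cD_{1/2}u\leq f$ in
$\Omega\subset B_R$ with $u\geq0$ outside $\Omega$ satisfies
\[
-\inf u\leq CR^{1-d/p}\|f\|_{L^p(\Omega)},\qquad p>d.
\]
The same bound, with $C/a_0$ in place of $C$, holds for
\[
\int_{\RR^d}\delta u(x,y)\,\frac{a(x,y/|y|)}{|y|^{d+1}}\,\di y\leq f(x),
\]
provided that $a\geq a_0>0$ and each $a(x,\cdot)$ is integrable on the sphere. No
upper bound on $a$ and no regularity in $x$ are needed. Both statements fail for
$p=d$. Indeed, $\|(-\Delta)^{1/2}u\|_d\leq C\|\nabla u\|_d$ by the boundedness of
the Riesz transforms, while $\|\nabla u\|_d$ does not control $\|u\|_\infty$ on
$C_c^\infty(B_1)$.
\end{example}

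The next example shows that the range of exponents in Theorem~\ref{main}(i) is
also optimal in the diagonal case.

\begin{example}
Consider case (D), and let $0<\eps<1$. Let $J$ be uniform on $\{1,\dots,d\}$.
Given $J$, let $X_0$ have independent coordinates, the $J$th standard normal and
the others uniform on $[-\eps,\eps]$. Take $\eta$ and $\tau$ independent of each
other and of $(J,X_0)$, and put
\[
V=X_0+\eta^J_\tau e_J,\qquad\kappa=\sum_i\PP(J=i\mid V)\,\delta_{e_i}.
\]
Equation \eqref{eq-stat} holds for $\delta_{e_J}$ by
Proposition~\ref{prop-equation}, and hence for $\kappa$ by conditioning on $V$.
Given $J=i$, the $i$th coordinate of $V$ has a continuous positive density that
does not depend on $\eps$. With $Q=[-\eps,\eps]^d$ it follows that
$\PP(V\in Q)\geq c\eps$, and that $\det\kappa\geq c$ on $\{V\in Q\}$. For
$f=\mathbf 1_Q$, estimate \eqref{eq-main1} would give $\eps\leq C\eps^{d/p}$.
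Thus it fails for every $p<d$.
\end{example}

We close by relating the endpoint estimate to a known inequality of harmonic
analysis.

\begin{example}\label{ex-kakeya}
Let $g_1,\dots,g_M$ be bounded nonnegative Borel functions on $\TT^d$, where
$g_l$ is invariant under translations in the direction $\theta_l\in S^{d-1}$. Let
$V=X_0$ be uniform on $[0,2\pi]^d$, and put $\kappa=\sum_lg_l(V)\delta_{\theta_l}$.
In case (C), \eqref{eq-stat} holds with $q=0$ for all smooth periodic $\varphi$.
Theorem~\ref{endpoint}(i) and duality give
\[
\int_{\TT^d}\Big(\sum_{l_1,\dots,l_d}g_{l_1}\cdots g_{l_d}\,
|\det(\theta_{l_1},\dots,\theta_{l_d})|\Big)^{\frac1{d-1}}\di x
\leq C\Big(\sum_l\|g_l\|_{L^1(\TT^d)}\Big)^{\frac d{d-1}}.
\]
For indicator functions of tubes, this is a periodic form of Guth's endpoint
multilinear Kakeya inequality \cite{Guth}. It corresponds to particles that never
change their direction, whereas Theorem~\ref{endpoint} allows the direction to
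change in an arbitrary predictable way. Taking $d$ thin tubes around the
coordinate axes shows that the exponent $d$ in Theorem~\ref{endpoint}(i) cannot
be lowered.
\end{example}

\end{document}
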